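\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\osc}{osc}

\title{The size effect for dilute weak membranes and random fuse networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the order of the largest current in a supercritical percolation network, and hence of the load at which the first spring of a dilute weak membrane breaks. In a box of side $L$ under a unit field, the largest current is of order $\log L/\log\log L$ for $d=2$ and of order $(\log L)^{(d-1)/(2d-3)}$ for $d\geq3$, for every $p\in(p_c,1)$. This identifies the exponent in the size effect predicted by Duxbury, Leath and Beale. We also find the sharp tail of the gradient of the corrector on the infinite cluster.
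\end{abstract}

\section{Introduction}

Networks of springs that break beyond a threshold appear both in image segmentation and in the theory of brittle fracture. A basic example is the weak membrane of Blake and Zisserman \cite{BZ}, with energy
\begin{align}\label{membrane}
F(u)=\sum_{e}\min\{|\nabla u(e)|^2,c_e\},
\end{align}
where $e$ runs over the edges of a box in $\Z^d$. After rescaling, its global minimizers are described by a functional of Mumford--Shah type \cite{Ch}, also for random or oscillating thresholds \cite{BP,Kr}. We consider the dilute case, in which the $c_e$ are independent and equal $1$ with probability $p$ and $0$ otherwise. In electrical terms this is the random fuse network of \cite{ARH}.

\bigskip

A membrane that is loaded gradually stays in its elastic state until the first spring reaches its threshold. The corresponding load is the inverse of the largest current $I_{\max}$ produced by a unit field. It is governed by rare defects, and the homogenized energy does not determine it. Duxbury, Beale and Leath \cite{DBL,DLB} argued that in a box of side $L$
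\begin{align*}
I_{\max}\approx(\log L)^{\alpha},\qquad\text{with}\qquad\frac1{2(d-1)}\leq\alpha\leq1 .
\end{align*}
Particular defects, such as cracks separated by a single bond and funnels, were examined in \cite{LD,MG}; see \cite{ANZ} for a survey. These arguments are heuristic, and they depend on guessing the most dangerous defect.

On the mathematical side, harmonic functions on the infinite cluster are well understood on large scales \cite{Ba,AD}, and so are averaged quantities such as the diffusivity \cite{GZ}. Dario \cite{Da} proved that the corrector has stretched exponential tails with a small unspecified exponent. This gives $I_{\max}\leq(\log L)^C$ for some $C$. Bou-Rabee, Cooperman and Dario \cite{BCD} showed that the cluster carries no nonconstant Lipschitz harmonic function. To our knowledge, neither $\alpha$ nor the optimal tail exponent was known in any dimension.

\bigskip

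In this article we prove that, up to constant factors,
\begin{align*}
I_{\max}\asymp\frac{\log L}{\log\log L}\quad(d=2),\qquad I_{\max}\asymp(\log L)^{\frac{d-1}{2d-3}}\quad(d\geq3).
\end{align*}
In particular $\alpha=2/3$ in dimension three. For $d\geq3$ this order is attained by an insulated tube parallel to the field. A tube of length $t$ and cross-section $t$ has resistance of order one, so it can drive a current of order $t$ through a single edge. Its wall consists of about $t^{(2d-3)/(d-1)}$ missing edges.

\bigskip

The main point is that no other defect does better. We use the separation of surface and bulk contributions in Kreutz's homogenization theorem \cite[Lemma 4.3]{Kr}, which has its continuum origin in works such as \cite{BDV}. There a discrete coarea formula and H\"older's inequality select a level that cuts few unbroken springs. We make this selection in a sequence of thin bands of values of the potential of a dipole. The resulting cuts enclose sets whose volume is controlled by the total area of the defects. The small values of the dipole potential form the bulk contribution. We estimate it by comparison with a typical configuration, chosen by Talagrand's inequality \cite{Ta}.

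Several ingredients are classical. Truncating potentials at a sequence of levels is a standard device for equations with measure data \cite{BG}. Our counting of contours follows \cite{MR,Pe}. The combination of Green's functions with concentration inequalities is familiar in stochastic homogenization \cite{GO,Da}.

\bigskip

Section 2 collects notation and known results, and section 3 contains the main theorem. We prove the upper bound in section 4. In section 5 we construct the defects and conclude.

\section{Notation and Preliminaries}

We fix $d\geq2$ and $p\in(p_c,1)$, where $p_c$ is the threshold of bond percolation on $\Z^d$. Constants $c,C>0$ depend only on $d$ and $p$ and may change from line to line. Distances are taken in the maximum norm, $Q_r(z)=\{x\in\Z^d:|x-z|\leq r\}$ and $Q_r=Q_r(0)$. A box is a product of finite intervals of integers. We write $h(x)=x_1$.

Under $\PP$ the edges are independently open ($\omega_e=1$) with probability $p$ and closed ($\omega_e=0$) otherwise. The infinite open cluster is $\CC_\infty$, and $\partial_\omega A$ is the set of open edges with exactly one endpoint in $A$. For $e=\{x,x+e_k\}$ we set $\nabla f(e)=f(x+e_k)-f(x)$, and $\bar f(e)$ is the mean of the two values. We define
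\begin{gather*}
\langle f,g\rangle_\omega=\sum_e\omega_e\nabla f(e)\nabla g(e),\qquad E_\omega(f)=\langle f,f\rangle_\omega,\\
\Delta_\omega f(x)=\sum_{y\sim x}\omega_{xy}(f(y)-f(x)).
\end{gather*}
The resistance $R_\omega(x,y)$ is the best constant in $|f(x)-f(y)|^2\leq R_\omega(x,y)E_\omega(f)$.

For a box $\Lambda$, let $u_\Lambda$ solve $\Delta_\omega u_\Lambda=0$ in $\Lambda$ with $u_\Lambda=h$ outside $\Lambda$. A cluster contained in $\Lambda$ is called an \emph{island}. On an island we let $u_\Lambda$ be the mean of $h$.

\begin{definition}
A cube $Q$ of side $n$ is \emph{well connected} if the open edges in $Q$ have a component $\CC(Q)$ that touches all faces, meets every subcube of side $\lceil n/100\rceil$, and contains every open path in $Q$ of diameter at least $n/100$.
\end{definition}

\begin{theorem}\label{known}
There is $\sigma\in(0,1)$ such that the following hold.
\begin{itemize}
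\item[(i)] \emph{(\cite{PP,AP})} A cube of large side $n$ is well connected with probability at least $1-e^{-cn}$.
\item[(ii)] \emph{(\cite[Chapter 8]{Gr})} The cluster of $0$ is finite and has diameter at least $n$ with probability at most $Ce^{-cn}$.
\item[(iii)] \emph{(\cite[Theorem 1]{Ba})} There are $S_x$ with $\PP(x\in\CC_\infty,\,S_x\geq n)\leq Ce^{-cn^\sigma}$ such that the continuous-time simple random walk on $\CC_\infty$ satisfies
\[
ct^{-d/2}e^{-C|x-y|^2/t}\leq P_x(X_t=y)\leq Ct^{-d/2}e^{-c|x-y|^2/t}
\]
for $x,y\in\CC_\infty$ and $t\geq\max\{1,S_x,\|x-y\|_1\}$.
\item[(iv)] \emph{(\cite[Theorem 1]{Da})} The corrector $\chi$, that is, the sublinear function on $\CC_\infty$ with $\Delta_\omega(h+\chi)=0$, which is unique up to a constant, satisfies
\[
\PP\big(x,y\in\CC_\infty,\ |\chi(x)-\chi(y)|\geq\lambda\log^{1/2}(2+|x-y|)\big)\leq Ce^{-c\lambda^\sigma}.
\]
\end{itemize}
\end{theorem}

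\begin{theorem}[Talagrand \cite{Ta}]\label{tal}
Let $\mathcal G$ depend on finitely many edges and have probability at least $1/2$, and let $\lambda>0$. With probability at least $1-2e^{-\lambda^2/4}$, the configuration $\omega$ has the following property. For every family of weights $a_e\geq0$ there is $\omega'\in\mathcal G$ with
\[
\sum_{e:\,\omega_e\neq\omega'_e}a_e\leq\lambda\Big(\sum_ea_e^2\Big)^{1/2}.
\]
\end{theorem}

We will tile $\Z^d$ by cubes of a large side $m$. For a tile $Q$, let $Q^+$ be the concentric cube of side $9m$. We call $Q$ \emph{good} if $Q^+$ is well connected, and \emph{bad} otherwise. Disjoint cubes are independent, so
\begin{align}\label{badtiles}
\PP(k\text{ given tiles are all bad})\leq e^{-cmk}.
\end{align}

We record two standard consequences of Theorem \ref{known}.

\begin{lemma}\label{cross}
Let $m$ be large and $m\leq n\leq m^d$. With probability at least $1-e^{-cm}$, the box $[0,n]\times[0,m]^{d-1}$ contains $cm^{d-1}$ open paths joining the faces $x_1=0$ and $x_1=n$, such that no edge is used by more than $C$ of them.
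\end{lemma}
\begin{proof}
Cover the box by an array of cubes of a large fixed side $9K$, flush with its faces and with spacing between $K/2$ and $K$. The components $\CC(\cdot)$ of neighbouring well connected cubes are joined. Split the array into at least $cm^{d-2}$ planar layers along the first direction, each with $b\geq cm$ rows.

Suppose that a layer has fewer than $b/2$ disjoint crossings by well connected cubes. By Menger's theorem and planar duality it contains a top-to-bottom path, with diagonal steps allowed, at least half of whose cubes are not well connected. For large $K$, counting paths as in (\ref{badtiles}) bounds the probability of this by $Cne^{-b}$. We conclude by summing over the layers.
\end{proof}

\begin{lemma}\label{rough}
There is $C_0$ such that, for large $R$, for every box $\Lambda$ of diameter at most $R$ and for $\lambda\geq(\log R)^{C_0}$,
\[
\PP(\|u_\Lambda-h\|_\infty>\lambda)\leq\exp(-\lambda^{\sigma/2}).
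\]
\end{lemma}
\begin{proof}
By the maximum principle, $|u_\Lambda-h|$ is bounded on $\CC_\infty$ by the oscillation of $\chi$ within distance $1$ of $\Lambda$. On a finite cluster it is bounded by the diameter of the cluster. Apply Theorem \ref{known}(ii),(iv) and a union bound.
\end{proof}

Finally we introduce dipoles. Let $x,y$ belong to one cluster that is not an island. The \emph{dipole potential} of $(x,y)$ in $\Lambda$ is the function $v$ that vanishes outside $\Lambda$ and on the islands and satisfies
\begin{align}\label{dipole}
\langle v,f\rangle_\omega=f(x)-f(y)\qquad\text{for all $f$ vanishing outside $\Lambda$.}
\end{align}
Testing with $u_\Lambda-h$ gives
\begin{align}\label{repr}
(u_\Lambda-h)(x)-(u_\Lambda-h)(y)=-\langle v,h\rangle_\omega .
\end{align}
For an interval $J$, let $\tau_J(s)=\int_0^s1_J$. Testing with $\tau_J(v)$ gives
\begin{align}\label{band}
E_\omega(\tau_J(v))\leq\langle v,\tau_J(v)\rangle_\omega=|J\cap[v(y),v(x)]|\leq|J|.
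\end{align}
In particular $\tau_J(v)=0$ when $J$ misses $[v(y),v(x)]$. Therefore
\begin{align}\label{sup}
\|v\|_\infty\leq v(x)-v(y)=E_\omega(v)\leq R_\omega(x,y).
\end{align}
For $s>0$ we write $v_s=\tau_{[-s,s]}(v)$. By convexity, $\Delta_\omega(v-s)^+\geq-1_{\{x\}}$ everywhere, and this Laplacian has sum zero. Its $\ell^1$ norm is thus at most $2$. The same holds for $(-v-s)^+$, so
\begin{align}\label{mass}
\sum_{\Z^d}|\Delta_\omega(v-v_s)|\leq4,\qquad\sum_\Lambda|\Delta_\omega v_s|\leq6 .
\end{align}

\section{The Main Theorem}

The current through an edge $e$ is $I_\Lambda(e)=\omega_e|\nabla u_\Lambda(e)|$. In infinite volume we set $I_{\Z^d}(e)=\omega_e|\nabla(h+\chi)(e)|$ on $\CC_\infty$, and $I_{\Z^d}(e)=0$ elsewhere. We define
\begin{align*}
\Theta(B)=\begin{cases}B/\log B&d=2,\\ B^{\frac{d-1}{2d-3}}&d\geq3,\end{cases}
\qquad\qquad
\Psi(t)=\begin{cases}t\log t&d=2,\\ t^{\frac{2d-3}{d-1}}&d\geq3.\end{cases}
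\end{align*}
These functions are inverse to each other up to constant factors.

\begin{theorem}\label{main}
Let $d\geq2$ and $p\in(p_c,1)$.
\begin{itemize}
\item[(i)] Almost surely, for all large $L$,
\[
c\,\Theta(\log L)\leq\max_eI_{Q_L}(e)\leq C\,\Theta(\log L).
\]
\item[(ii)] For all large $t$,
\[
e^{-C\Psi(t)}\leq\PP\Big(\max_{1\leq k\leq d}I_{\Z^d}(\{0,e_k\})>t\Big)\leq e^{-c\Psi(t)}.
\]
\end{itemize}
\end{theorem}

The theorem follows from Lemma \ref{local} and Propositions \ref{upper} and \ref{lower}. The deduction is given at the end of section 5.

\begin{corollary}
Consider (\ref{membrane}) on $Q_L$ with $c_e=\omega_e$ and boundary datum $\lambda x_1$. Let $\lambda_L$ be the smallest load at which a spring of the elastic solution reaches its threshold. Almost surely, for large $L$,
\[
\lambda_L\asymp\frac{\log\log L}{\log L}\quad(d=2),\qquad\lambda_L\asymp(\log L)^{-\frac{d-1}{2d-3}}\quad(d\geq3).
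\]
\end{corollary}
\begin{proof}
The elastic solution is $\lambda u_{Q_L}$, so $\lambda_L=1/\max_eI_{Q_L}(e)$.
\end{proof}

\begin{remark}
The result concerns the first failure. We make no claim about the cascade of failures that follows it. The linear datum is imposed on the whole boundary, whereas simulations often use two electrodes with free or periodic sides. Part (ii) involves no boundary condition.
\end{remark}

\section{Asymptotic Analysis}

Throughout, $B$ is a large parameter, and we neglect events of probability $e^{-B}$. We first reduce to boxes whose size is polynomial in $B$.

\begin{lemma}\label{local}
There is $\kappa\geq2$ with the following property for large $B$ and $R=\lceil B^\kappa\rceil$. Let $\Lambda$ be $\Z^d$ or a box of diameter at most $e^B$, let $z$ be within distance $1$ of $\Lambda$, and set $\Lambda'=\Lambda\cap Q_R(z)$. With probability at least $1-e^{-10B}$,
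\[
|I_\Lambda(e)-I_{\Lambda'}(e)|\leq1\qquad\text{for all }e\subset Q_B(z).
\]
\end{lemma}
\begin{proof}
Let $f=u_\Lambda-u_{\Lambda'}$, where $u_{\Z^d}=h+\chi$ with $\chi$ normalized to vanish at a point of $\CC_\infty\cap Q_R(z)$. Let $\rho=B^{C_1}$, with $C_1$ large and independent of $\kappa$. By Theorem \ref{known} and Lemma \ref{rough}, the following hold in $Q_{2R}(z)$ with the required probability:
\begin{itemize}
\item $|f|\leq\rho$ and $S_x\leq\rho$ on $\CC_\infty$;
\item finite clusters have diameter at most $\rho$;
\item every cube of side $\rho$ meets $\CC_\infty$.
\end{itemize}
On finite clusters meeting $Q_B(z)$ the two currents agree, so we work on $\CC_\infty$. There $f$ is harmonic in $\Lambda'$ and vanishes outside $\Lambda$.

Let $\rho\leq r\leq R/M$ and start the walk in $Q_r(z)$. The probability that it reaches distance $Mr$ from $z$ before time $r^2$ tends to $0$ as $M\to\infty$, uniformly. This follows from the Gaussian upper bound, the Carne--Varopoulos bound and the strong Markov property. The upper bound also gives a fixed $M_0$ such that $Q_{M_0r}(x)$ contains at least $cr^d$ points of $\CC_\infty$, for each $x\in\CC_\infty\cap Q_{4M_0r}(z)$. By the lower bound, the walk is at each of these points at time $r^2$ with probability at least $cr^{-d}$.

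Fix $M$ large. If $Q_{Mr}(z)\subset\Lambda$, two walks can be coupled to meet with probability $c$ before leaving $Q_{Mr}(z)$. Hence
\[
\osc_{Q_r(z)}f\leq(1-c)\osc_{Q_{Mr}(z)}f .
\]
If $Q_r(z)\not\subset\Lambda$, one of the cubes $Q_{M_0r}(x)$ lies outside $\Lambda$. The walk then leaves $\Lambda$ first with probability $c$, so
\[
\sup_{Q_r(z)}|f|\leq(1-c)\sup_{Q_{Mr}(z)}|f|.
\]
Along $r=\rho M^j$, the second estimate applies above some scale and the first below it, with at most one step omitted. Thus $\osc_{Q_\rho(z)}f\leq C\rho(\rho/R)^c$, which is at most $1$ for large $\kappa$.
\end{proof}

From now on $\kappa$ and $R=\lceil B^\kappa\rceil$ are fixed as in Lemma \ref{local}, and
\[
\ell=\lceil(\log B)^{C_0+2}\rceil .
\]
In the rest of this section, $\Lambda$ is a box of diameter at most $2R$.

\begin{proposition}\label{upper}
For large $B$ the following hold with probability at least $1-e^{-B}$.
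\begin{itemize}
\item[(i)] $I_\Lambda(e)\leq C\Theta(B)$ for every edge $e$.
\item[(ii)] Let $d\geq3$ and $1\leq S\leq\log B$. If $x,y$ belong to a cluster that is not an island and $R_\omega(x,y)\leq S$, then
\[
|(u_\Lambda-h)(x)-(u_\Lambda-h)(y)|\leq CS^{1/2}\Theta(B).
\]
\end{itemize}
\end{proposition}

By (\ref{repr}) we have to estimate $\langle v,h\rangle_\omega$. The next two lemmas treat the small and the large values of $v$. We postpone their proofs until after that of the proposition.

\begin{lemma}[Bulk contribution]\label{bulk}
With probability at least $1-2e^{-2B}$, every dipole potential $v$ and every $s>0$ satisfy
\[
|\langle v_s,h\rangle_\omega|\leq C\ell^{d+1}\big(1+\sqrt{sB}\big)+CsB\ell^{d-2}.
\]
\end{lemma}

\begin{lemma}[Surface contribution]\label{surface}
Let $d\geq3$. With probability at least $1-e^{-2B}$ the following holds. If $v$ is a dipole potential with $|v|\leq S$, if $0<\delta\leq1\leq S$, and if $s=2^{-j}\delta$ with an integer $j\geq0$, then
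\[
\sum_e\omega_e|\nabla(v-v_s)|\leq C\Big(\delta B+\frac S\delta\big(\delta^{-\frac1{d-2}}+\ell^3\big)+s^{-\frac1{d-2}}+j\ell^3\Big).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{upper} for $d\geq3$]
Let $t=S^{1/2}\Theta(B)$ and $\delta=t/B$. Choose $s=2^{-j}\delta$ comparable to $\delta\ell^{2-d}$. By (\ref{sup}), the dipole potential of $(x,y)$ satisfies $|v|\leq S$. Lemma \ref{bulk} gives
\[
|\langle v_s,h\rangle_\omega|\leq C\ell^{d+1}\sqrt t+Ct\leq Ct .
\]
Moreover,
\[
\delta B=t,\qquad S\delta^{-\frac{d-1}{d-2}}=S^{1-\frac{d-1}{2(d-2)}}\Theta(B)\leq t .
\]
Since $1/\delta$ is a positive power of $B$ up to a logarithmic factor, the remaining terms in Lemma \ref{surface} are smaller than $t$. Hence $|\langle v-v_s,h\rangle_\omega|\leq Ct$, and (ii) follows from (\ref{repr}).

The endpoints of an open edge satisfy $R_\omega\leq1$, and islands carry no current. So (ii) with $S=1$ gives (i).
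\end{proof}

\begin{proof}[Proof of Proposition \ref{upper} for $d=2$]
Let $r=\lceil C_2B\rceil$ with $C_2$ large. We apply Lemma \ref{cross} to four rectangles around each point $z$ within distance $1$ of $\Lambda$. With probability at least $1-e^{-2B}$, each annulus $Q_{2r}(z)\setminus Q_r(z)$ then contains $cr$ open circuits around $Q_r(z)$, with bounded overlap. We assume this and the event of Lemma \ref{bulk}, and write $u=u_\Lambda$.

\medskip
\textbf{Step 1:} If $x,y\in Q_r(z)$ belong to one cluster, then
\begin{align}\label{osc2}
|u(x)-u(y)|\leq CB .
\end{align}
We may assume that the cluster is not an island. Let $v$ be the dipole potential, and suppose that its maximum $M$ outside $Q_{2r}(z)$ is positive. We claim that each circuit $\Gamma$ contains a point where $v\geq M$ and a point where $v\leq0$.

Let $A$ be an open component of $\{v\geq M\}$. It is not a whole cluster, so $\langle v,1_A\rangle_\omega>0$, and (\ref{dipole}) gives $x\in A$. One such component reaches outside $Q_{2r}(z)$ and therefore meets $\Gamma$.

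Suppose next that $v>0$ on $\Gamma$. Let $A$ be the union of $\{v>0\}$ and the interior of $\Gamma$. Then $A\subset\Lambda$ contains $x$ and $y$, so $\langle v,1_A\rangle_\omega=0$. But $\partial_\omega A$ is nonempty and $v$ strictly decreases along each of its edges, a contradiction. This proves the claim.

The function $g=\tau_{[0,M]}(v)$ thus varies by $M$ along each circuit. By (\ref{band}),
\[
crM\leq\sum_{e\subset Q_{2r}(z)}\omega_e|\nabla g|\leq Cr\sqrt M .
\]
Hence $M\leq C$, and the same holds for $-v$. For a large constant $s$, the function $v-v_s$ is therefore supported in $Q_{2r}(z)$. By (\ref{mass}),
\[
|\langle v-v_s,h\rangle_\omega|=\Big|\sum(h-h(z))\Delta_\omega(v-v_s)\Big|\leq Cr .
\]
Together with Lemma \ref{bulk} and (\ref{repr}), this gives (\ref{osc2}).

\medskip
\textbf{Step 2:} Let $e=\{x,y\}$ be open with $I=u(x)-u(y)$ large. By Step 1, $I\leq CB$. After changing the signs of $u$ and $h$ and exchanging $x$ and $y$ if necessary, we have $u(x)\geq h(x)+(I-1)/2$. In particular $x\in\Lambda$.

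Let $\varrho=\min\{I/4,r\}\geq cI$. Define $\psi=(u-u(x))^+$ on the cluster of $x$ and $\psi=0$ elsewhere. Since $\psi$ vanishes on $Q_\varrho(x)\setminus\Lambda$, we have $\Delta_\omega\psi\geq0$ in $Q_\varrho(x)$. The current entering $x$ is at least $I$, so $\Delta_\omega\psi(x)\geq I$. By Step 1, $H=\max_{Q_\varrho(x)}\psi\leq CB$.

Let $\zeta$ be a logarithmic cut-off supported in $Q_{\varrho-1}(x)$, with $\zeta(x)=1$ and $\sum|\nabla\zeta|^2\leq C/\log\varrho$. We use the elementary inequality $\langle g,\zeta^2/g\rangle_\omega\leq E_\omega(\zeta)$ for the function $g=2H-\psi$, which is positive on $Q_\varrho(x)$. It gives
\[
\frac I{2H}\leq\sum\zeta^2\frac{\Delta_\omega\psi}{2H-\psi}\leq\frac C{\log\varrho}.
\]
Thus $I\log I\leq CB$, which is (i).
\end{proof}

\begin{proof}[Proof of Lemma \ref{bulk}]
Let $\mathcal G$ be the set of configurations with $\|u_\Lambda-h\|_\infty\leq\ell$. By Lemma \ref{rough}, $\PP(\mathcal G)\geq1/2$. We assume that $\omega$ has the property of Theorem \ref{tal} with $\lambda=3\sqrt B$.

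Consider the tiles of side $\ell$ within distance $1$ of $\Lambda$. Since $\ell/\log R\to\infty$, (\ref{badtiles}) and a union bound show that at most $CB/\ell$ of them are bad, with probability at least $1-e^{-2B}$. We assume this as well.

Choose $\eta:\Z^d\to[0,1]$ with $|\nabla\eta|\leq1/\ell$ that vanishes within distance $1$ of these bad tiles and equals $1$ beyond distance $\ell+1$. The edges with $\bar\eta<1$ are covered by at most $CB/\ell$ tiles.

\medskip
\textbf{Step 1:} Extension. Call a cluster large if its diameter is at least $\ell$. On an island that is not large, let $w$ be the value of $v_s$ at a nearest vertex of a large cluster. Elsewhere let $w=v_s$. Then $w=0$ outside $\Lambda$, $|w|\leq s$, and $\nabla w=\nabla v_s$ on open edges.

Let $Q$ be a good tile and let $z$ be within distance $1$ of $Q$. We claim that $w(z)$ differs from a value of $v_s$ on $\CC(Q^+)$ by at most $\sum_{e\subset Q^+}\omega_e|\nabla v_s|$.

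Every vertex of a large cluster within distance $2\ell$ of $Q$ belongs to $\CC(Q^+)$. This proves the claim if $z$ is in a large cluster. It also proves it if $z$ is in an island that is not large, because $\CC(Q^+)$ comes within distance $\ell/5$ of $z$. In the remaining case an open path in $Q^+$ joins $z$ to a vertex outside $\Lambda$, where $v_s=0$. Since $\Lambda$ is a box, some subcube of $Q^+$ of side $\ell$ lies outside $\Lambda$. So $v_s$ also vanishes somewhere on $\CC(Q^+)$, and the claim follows.

Consequently, every edge $e$ meeting a good tile $Q$, open or closed, satisfies
\[
|\nabla w(e)|^2\leq C\ell^d\sum_{e'\subset Q^+}\omega_{e'}|\nabla v_s(e')|^2 .
\]
Summing and using (\ref{band}), we obtain $\sum_e\bar\eta^2|\nabla w|^2\leq C\ell^{2d}s$.

\medskip
\textbf{Step 2:} Comparison. Theorem \ref{tal}, with the weights $\bar\eta|\nabla w|$, gives $\omega'\in\mathcal G$ such that
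\begin{align}\label{hamming}
\sum_e|\omega_e-\omega'_e|\,\bar\eta\,|\nabla w|\leq C\ell^d\sqrt{sB}.
\end{align}
Let $u'$ be the function $u_\Lambda$ for $\omega'$. Then $|\nabla u'|\leq3\ell$. Testing its equation with $\zeta^2(u'-h)$, for a cut-off $\zeta$ on the scale $\ell$, gives
\begin{align}\label{cacc}
\sum_{e\cap Q\neq\emptyset}\omega'_e|\nabla u'|^2\leq C\ell^d\qquad\text{for every tile }Q.
\end{align}
We have $\langle u',\eta w\rangle_{\omega'}=0$ and $\nabla(\eta w)=\bar\eta\nabla w+\bar w\nabla\eta$. Therefore
\begin{align*}
\langle u',v_s\rangle_\omega={}&\sum_e\omega_e(1-\bar\eta)\nabla u'\nabla v_s+\sum_e(\omega_e-\omega'_e)\bar\eta\nabla u'\nabla w\\
&-\sum_e\omega'_e\bar w\nabla u'\nabla\eta .
\end{align*}
By H\"older's inequality and (\ref{band}), the first sum is at most $C\ell(B\ell^{d-1})^{1/2}s^{1/2}$ in absolute value. By (\ref{hamming}), the second is at most $C\ell^{d+1}\sqrt{sB}$. By (\ref{cacc}), the third is at most $C(s/\ell)(B/\ell)\ell^d$.

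Finally, (\ref{mass}) gives $|\langle u'-h,v_s\rangle_\omega|\leq6\ell$. The lemma follows.
\end{proof}

For Lemma \ref{surface} we need an isoperimetric inequality in which all large defects together cost at most $CB$.

\begin{lemma}\label{iso}
With probability at least $1-e^{-2B}$ the following holds. For every family of disjoint sets $A_k\subset\Lambda$, none of which contains a whole cluster, there are $\mu_k\geq0$ with $\sum_k\mu_k\leq CB$ and
\[
|A_k|\leq C\big(|\partial_\omega A_k|+\mu_k\big)^{\frac d{d-1}}+\ell^3|\partial_\omega A_k| .
\]
\end{lemma}
\begin{proof}
We now use tiles of a large fixed side $K$. A set of tiles is $*$-connected if it is connected when diagonal steps are allowed.

Consider the sets $X$ of $n$ tiles meeting $\Lambda$ whose $*$-components all have at least $\ell$ elements. Their number is at most $C^n(2R+1)^{dn/\ell}\leq C_3^n$, with $C_3$ independent of $K$. By (\ref{badtiles}), at least a quarter of the tiles of a given $X$ are bad with probability at most $2^ne^{-cKn}$. For large $K$ we may therefore assume, with the stated probability, that
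\begin{align}\label{peierls}
\text{every such $X$ with at least $|X|/4$ bad tiles has $|X|\leq3B$.}
\end{align}

Let $A$ be an open component of some $A_k$. Then $\emptyset\neq\partial_\omega A\subset\partial_\omega A_k$. If $|A|\leq\ell^3$, we have $|A|\leq\ell^3|\partial_\omega A|$.

Otherwise, let $T$ be the set of tiles meeting $A$. Let $\Gamma(A)$ consist of the tiles of $T$ that share a face with the infinite component of the complement of $T$. This set is $*$-connected \cite{DP,Ti}. By the isoperimetric inequality in $\Z^d$,
\[
|\Gamma(A)|\geq c|A|^{\frac{d-1}d}\geq\ell .
\]
Let $Q\in\Gamma(A)$ be good. Then $A$ meets $\CC(Q^+)$, and $\CC(Q^+)$ also meets a neighbouring tile that is disjoint from $A$. So $Q^+$ contains an edge of $\partial_\omega A$. If at least half of the tiles of $\Gamma(A)$ are good, it follows that $|A|^{(d-1)/d}\leq C|\partial_\omega A|$.

In the opposite case we call $A$ defective. Let $\mu_k$ be the sum of $|\Gamma(A)|$ over the defective components of $A_k$. Summing over components gives the asserted inequality.

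It remains to bound $\sum_k\mu_k$. Go through all defective components in some order. Select $A$ if at least half of the bad tiles of $\Gamma(A)$ lie in none of the contours selected before. Let $X$ be the union of the selected contours. At least a quarter of its tiles are bad, so $|X|\leq3B$ by (\ref{peierls}).

Every defective $A$, selected or not, satisfies $|\Gamma(A)\cap X|\geq|\Gamma(A)|/4$. A tile meets at most $K^d$ of the disjoint sets $A$. Hence $\sum_k\mu_k\leq4K^d|X|\leq CB$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{surface}]
We assume the event of Lemma \ref{iso}. By symmetry it suffices to estimate $(v-s)^+$.

Let $s_k=2^k\delta$ for $k\leq0$ and $s_k=(k+1)\delta$ for $k\geq0$. Set $J_k=[s_k,s_{k+1}]$ and $\delta_k=|J_k|$. The discrete coarea formula reads
\[
m_k:=\sum_e\omega_e|\nabla\tau_{J_k}(v)|=\int_{J_k}|\partial_\omega\{v>r\}|\,\mathrm dr .
\]
We have to bound $\sum_{k\geq-j}m_k$.

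By this formula there are levels $a_k$ and $b_k$, interior to $J_{k-1}$ and $J_{k+1}$ respectively, such that $A_k=\{a_k<v\leq b_k\}$ satisfies
\begin{align}\label{cuts}
|\partial_\omega A_k|\leq P_k:=\frac{2(m_{k-1}+m_{k+1})}{\delta_k}.
\end{align}
The sets $A_k$ lie in $\Lambda$ and contain no whole cluster. They are disjoint within each residue class of $k$ modulo $3$. Applying Lemma \ref{iso} to the three classes, we obtain numbers $\mu_k$ with $\sum\mu_k\leq CB$.

An edge contributing to $m_k$ either has an endpoint in $A_k$, or its two values lie on opposite sides of $J_k$. By (\ref{band}) there are at most $1/\delta_k$ open edges of the second kind, and each contributes $\delta_k$. For the edges of the first kind we use H\"older's inequality and (\ref{band}). This gives
\begin{align*}
m_k&\leq1+C(\delta_k|A_k|)^{1/2}\\
&\leq1+C\delta_k^{1/2}(P_k+\mu_k)^{\frac d{2(d-1)}}+C(\ell^3\delta_kP_k)^{1/2}.
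\end{align*}
Since $d\geq3$, the exponent $d/(2(d-1))$ is less than $1$. Young's inequality and (\ref{cuts}) yield
\begin{align}\label{rec}
m_k\leq\frac1{16}(m_{k-1}+m_{k+1})+\delta_k\mu_k+C\delta_k^{-\frac1{d-2}}+C\ell^3 .
\end{align}

Multiply (\ref{rec}) by $\rho_k=\min\{1,4^{k+j}\}$ and sum over $k\leq S/\delta$. For larger $k$ we have $m_k=0$. All sums are finite and $\rho_k\leq4\rho_{k\pm1}$, so the first term on the right can be absorbed. We obtain
\[
\sum_{k\geq-j}m_k\leq C\delta B+C\sum_{k\leq S/\delta}\rho_k\big(\delta_k^{-\frac1{d-2}}+\ell^3\big).
\]
In the last sum, the indices $k\geq0$ contribute at most $C(S/\delta)(\delta^{-1/(d-2)}+\ell^3)$. The indices $k<0$ contribute at most $Cs^{-1/(d-2)}+C(j+1)\ell^3$. This proves the lemma.
\end{proof}

\section{Construction of the Critical Defects}

In this section we show that the bound of Proposition \ref{upper} is attained. We take $\Lambda=Q_R$ and omit integer parts.

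\begin{proposition}\label{lower}
For large $B$,
\[
\PP\Big(\max_{e\subset Q_B}I_\Lambda(e)\geq c\,\Theta(B)\Big)\geq e^{-B/2}.
\]
\end{proposition}

\begin{proof}[Proof for $d\geq3$]
We first record a bound on resistances. In a fully open cube of dimension $d\geq3$, all resistances are bounded by a constant. Suppose that the two end faces of a box as in Lemma \ref{cross} lie in fully open cubes, and that the box has the crossings given by that lemma. Averaging over the crossings and using H\"older's inequality, we get
\begin{align}\label{res}
R_\omega(x,y)\leq C(1+n/m^{d-1})
\end{align}
for $x$ in one cube and $y$ in the other. Only the edges of the box and the two cubes are used.

Let $\varepsilon$ be small and $M$ large, and set
\[
n=M\Theta(B),\qquad m=(\varepsilon B/n)^{\frac1{d-2}},\qquad m'=(\varepsilon B)^{\frac1d}.
\]
Then $m\leq m'/4$ for large $M$ and $B$. The tube is $T=[1,n-1]\times[0,m]^{d-1}$. Its attachment points are $x=0$ and $y=ne_1$. Consider the following event.
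\begin{itemize}
\item[a)] The cubes $[-m',0]\times[0,m']^{d-1}$ and $[n,n+m']\times[0,m']^{d-1}$ are fully open. So are the cubes of side $m$ at the two ends of $T$.
\item[b)] The two edges joining $T$ to $x$ and $y$ are open. All other edges leaving $T$ are closed.
\item[c)] Both $T$ and $[0,n]\times[m'/2,m']^{d-1}$ have the crossings of Lemma \ref{cross}.
\item[d)] The vertex $-m'e_1$ is joined to infinity in $\{x_1\leq-m'\}$.
\end{itemize}
Conditions a) and b) prescribe at most $C(m'^d+nm^{d-2})\leq C\varepsilon B$ edges. Conditions c) and d) are increasing and do not involve the edges closed in b). They have probability bounded below, by Lemma \ref{cross} and the Grimmett--Marstrand theorem \cite[Theorem 7.2]{Gr}. By Harris' inequality we can fix $\varepsilon$, independently of $M$, so that the event has probability at least $2e^{-B/2}$. Its intersection with the event of Proposition \ref{upper} then has probability at least $e^{-B/2}$.

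On this intersection, $x$ and $y$ belong to $\CC_\infty$. Since $\Theta(B)\leq B^{(d-1)/d}$, applying (\ref{res}) to the second box in c) gives $R_\omega(x,y)\leq CM$. By Proposition \ref{upper}(ii),
\[
u_\Lambda(y)-u_\Lambda(x)\geq n-CM^{1/2}\Theta(B)\geq n/2,
\]
once $M$ is fixed large enough.

The tube is attached to the rest of the network only at $x$ and $y$. With $M$ fixed, $m^{d-1}$ is comparable to $n$, so its resistance is bounded by (\ref{res}). The current through $\{0,e_1\}$ is therefore at least $cn$.
\end{proof}

\begin{proof}[Proof for $d=2$]
Let $n=\varepsilon B$. By Lemmas \ref{cross} and \ref{rough}, a set of configurations $\omega'$ of probability at least $1/2$ has two properties. First, the corresponding solution $u'$ satisfies $\|u'-h\|_\infty\leq\ell$. Second, every rectangle in $Q_{10n}$ with aspect ratio at most $100$ and short side at least $C\log n$ has the long crossings of Lemma \ref{cross}. Fix such an $\omega'$.

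\medskip
\textbf{Step 1:} Isolating a square. By (\ref{cacc}) there is $k\in[n,2n]$ such that the set $D$ of edges leaving $Q_k$ satisfies
\[
\sum_{e\in D}\omega'_e|\nabla u'|\leq Cn .
\]
The function $u'$ varies by at least $n$ along each horizontal crossing of $Q_n$. Hence $\sum_{e\subset Q_k}\omega'_e|\nabla u'|^2\geq cn^2$.

Define $\omega$ by closing $D$ and opening the set $D'$ of edges along the boundaries of $Q_k$ and $Q_{k+1}$. Let $u$ be the solution for $\omega$ and let $f=u-u'$. Every open edge in $Q_k$ now lies in an island, so $E_\omega(f)\geq cn^2$. The equations for $u$ and $u'$ give
\begin{align*}
E_\omega(f)&=\sum_e(\omega'_e-\omega_e)\nabla u'\nabla f\\
&\leq\sum_{e\in D}\omega'_e\nabla u'\nabla u+3\ell|D'|^{1/2}E_\omega(f)^{1/2}.
\end{align*}
The sum over $D$ is therefore at least $cn^2$.

The function $u$ is constant on the inner endpoints of $D$, and the total flux of $u'$ through $D$ is zero. So this sum is at most $Cn$ times the oscillation of $u$ over the outer endpoints. Consequently there are $f_1,f_2\in D$ whose outer endpoints $a,b$ satisfy
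\[
u(a)-u(b)\geq cn .
\]

\medskip
\textbf{Step 2:} Resistances. We claim that $R_\omega(a,b)\leq C\log n$, and that the same bound holds between the inner endpoints $a',b'$ of $f_1,f_2$.

Take coordinates at $a$ in which the open side of $Q_{k+1}$ runs along the positive first axis and the square lies below it. Consider the rectangles
\[
[2^i,2^{i+1}]\times[0,2^{i+2}]\quad\text{and}\quad[0,2^{i+2}]\times[2^i,2^{i+1}],\qquad C\log n\leq2^i\leq cn .
\]
They can be ordered so that long crossings of consecutive rectangles must intersect. Any long crossing of the first one meets the open side within distance $C\log n$ of $a$. Do the same at $b$, and link the two chains by a bounded number of rectangles of size comparable to $n$ that lie outside $Q_k$.

We obtain at most $C\log n$ rectangles $U_i$ with bounded overlap. For any function $g$, averaging over the crossings of $U_i$ gives one along which the variation of $g$ is at most $C(\sum_{e\subset U_i}\omega_e|\nabla g|^2)^{1/2}$. Joining these crossings and using H\"older's inequality, we find
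\[
|g(a)-g(b)|^2\leq C(\log n)\,E_\omega(g).
\]
The same construction inside $Q_k$ applies to $a'$ and $b'$.

\medskip
\textbf{Step 3:} Opening two edges. Open $f_1$ and $f_2$, and let $J$ be the current that then passes through the square. Outside $Q_k$ the new solution is $u-Jv$, where $v$ is the dipole potential of $(a,b)$ for $\omega$. Comparing the potential drops, we get
\[
u(a)-u(b)=J\big(2+R_\omega(a',b')+E_\omega(v)\big).
\]
By (\ref{sup}) and Step 2, $J\geq cn/\log n$.

We have changed $\omega'$ only in a set of $Cn$ edges determined by $k$. The resulting configurations thus have probability at least $(2n+2)^{-1}\min\{p,1-p\}^{Cn}$. This exceeds $e^{-B/2}$ for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For the upper bound in (i), take $B=(d+3)\log L$. Apply Lemma \ref{local} and Proposition \ref{upper} at every $z\in Q_{L+1}$. Then $\max_eI_{Q_L}(e)\leq C\Theta(B)$ outside an event of probability $CL^{-3}$.

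For the lower bound, take $B=\log(3L)$. Place $e^{3B/4}$ translates of $Q_R$ in $Q_L$ at mutual distance at least $2$. The events of Proposition \ref{lower} in these boxes are independent, so one of them occurs with probability at least $1-\exp(-e^{B/4})$. Lemma \ref{local} applies to all the boxes with probability at least $1-e^{-9B}$. The Borel--Cantelli lemma now gives (i).

For (ii) we use Lemma \ref{local} with $\Lambda=\Z^d$. Proposition \ref{upper} with $B=c\Psi(t)$ gives the upper bound. Proposition \ref{lower} with $B=C\Psi(t)$ shows that some edge of $Q_B$ carries a current larger than $t$ with probability at least $e^{-B/2}-e^{-10B}$. By translation invariance, the probability in (ii) is at least this number divided by $(2B+1)^d$.
\end{proof}

\end{document}
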